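\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{corollaryalph}[theoremalph]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\CF}{\mathcal F}
\newcommand{\CP}{\mathcal P}
\newcommand{\CR}{\mathcal R}
\newcommand{\bb}{\mathbf b}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Freezing is the only phase transition]
{Freezing is the only phase transition for products of $SL_2$ matrices and of isometries of hyperbolic spaces}
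\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take finitely many isometries of a Gromov hyperbolic space that generate a non-elementary semigroup, and let $P(t)$ be the pressure of $t$ times the displacement. For matrices in $SL_2$ this is, up to rescaling $t$, the growth rate of $\sum_{|w|=n}\|A_w\|^t$. We prove that $P$ is constant on a half-line $(-\infty,t_c]$, possibly empty, and that every $t>t_c$ has a unique equilibrium state. On $(t_c,+\infty)$ the pressure is $C^1$, and it is real-analytic when the space is CAT$(-1)$. As an application, the large deviation rate function of a finitely supported random walk is strictly convex, except for at most one affine piece that starts at $0$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
The subject of this paper is the thermodynamic formalism of products of matrices, and more generally of isometries, at \emph{negative} exponents. Given matrices $A_1,\dots,A_N$, one studies the exponential growth rate $P(t)$ of the sum of $\|A_{a_1}\cdots A_{a_n}\|^t$ over all words of length $n$. Positive $t$ describe the products that grow faster than typical ones. Negative $t$ describe those that grow more slowly.

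For $t\ge0$ the weights are submultiplicative and the theory is well developed. Under strong irreducibility and proximality, Le Page \cite{LP} proved analyticity near $0$, and Guivarc'h and Le Page \cite{GL} extended it to all $t>0$. Differentiability and uniqueness of the equilibrium state for $t>0$ only need irreducibility \cite{Fe,FK}.

For $t<0$ the sum favours words in which cancellations take place, and much less is known. There are results for positive matrices \cite{FL}, where nothing cancels, and for random walks on free groups \cite{La}, where cancellations are explicit. For general families, transfer operators on projective space have been used for negative $t$ close to $0$, by Xiao, Grama and Liu \cite{XGL} and by Rush \cite{Ru}. Some restriction is necessary. Mohammadpour and Quas \cite{MQ} found a strongly irreducible and proximal pair in $SL_2(\R)$ whose pressure has a corner at a negative parameter and is constant to the left of it. This raises the question of which phase transitions can occur at negative exponents.

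The same question arises in large deviation theory. Sert \cite{Se}, for matrices, and Boulanger, Mathieu, Sert and Sisto \cite{BMSS}, for hyperbolic spaces, proved large deviation principles with a convex rate function. Their subadditivity arguments do not say whether this function is strictly convex or analytic, and below the drift this depends on $P(t)$ for $t<0$. See \cite{DGR} for the related entropy spectrum of elliptic cocycles.

We answer the question for $SL_2$ and for all hyperbolic spaces: the only possible transition is a freezing one, and it happens at most once. To our knowledge this is the first result that covers the whole unfrozen range of parameters with no assumption of discreteness, positivity or domination. The shape of the answer and the strategy of the proof come from Leplaideur's work \cite{Le} on singular hyperbolic attractors. There, the measures carried by singularities play the part that measures of zero drift play here.

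\subsection{Settings and statement of results}
Let $(X,d)$ be a geodesic metric space with a base point $o$. It need not be proper. Write $(x\cdot y)_q=\frac12(d(q,x)+d(q,y)-d(x,y))$ and $(x\cdot y)=(x\cdot y)_o$. We assume that $X$ is $\delta$-hyperbolic:
\begin{equation}\label{eq-hyp}
(x\cdot z)_q\ge\min\{(x\cdot y)_q,(y\cdot z)_q\}-\delta\qquad\text{for all }x,y,z,q.
\end{equation}

Let $\CA$ be a finite alphabet and let $g_a$, $a\in\CA$, be isometries of $X$. For a word $w=a_1\dots a_n$ we set
$$|w|=n,\qquad g_w=g_{a_1}\cdots g_{a_n},\qquad D(w)=d(o,g_wo).$$
Throughout the paper the family is \emph{non-elementary}: among the $g_w$ there are two loxodromic isometries with disjoint pairs of fixed points at infinity.

Let $\varphi:\CA^\N\to\R$ be H\"older continuous. We write $\varphi(w)$ for the supremum, over the cylinder of $w$, of the Birkhoff sum of length $|w|$. Then $\varphi(uv)=\varphi(u)+\varphi(v)+O(1)$. The \emph{pressure} is
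$$P(t)=\lim_{n\to\infty}\frac1n\log\Xi_n(t),\qquad \Xi_n(t)=\sum_{|w|=n}e^{\varphi(w)+tD(w)}.$$
The limit exists because, up to a constant factor, $\Xi_n(t)$ is submultiplicative for $t\ge0$ and supermultiplicative for $t\le0$. The \emph{drift} of a shift-invariant probability $\nu$ is $\chi(\nu)=\lim\frac1n\int D(a_1\dots a_n)\,d\nu$. Jensen's inequality gives
\begin{equation}\label{eq-var}
h(\nu)+\int\varphi\,d\nu+t\chi(\nu)\le P(t).
\end{equation}

\begin{definition}
An \emph{equilibrium state} for $t$ is an invariant probability for which \eqref{eq-var} is an equality.
\end{definition}

\paragraph{\bf Some vocabulary}
The function $P$ is convex and non-decreasing. It tends to $+\infty$ at $+\infty$, since some $g_w$ is loxodromic. We set
$$P_0=\lim_{t\to-\infty}P(t),\qquad t_c=\inf\{t:\ P(t)>P_0\}.$$
Both belong to $[-\infty,+\infty)$. The family is \emph{rigid} if $D(w)-\alpha|w|$ is bounded for some $\alpha$, in which case $P$ is affine on $\R$. The space is \emph{strongly hyperbolic} if $e^{-(x\cdot z)_q}\le e^{-(x\cdot y)_q}+e^{-(y\cdot z)_q}$ for all $x,y,z,q$. Every CAT$(-1)$ space has this property \cite{NS}.

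\begin{theoremalph}\label{thA}
For every non-elementary family and every H\"older continuous $\varphi$, the following holds.
\begin{enumerate}
\item Every $t>t_c$ has exactly one equilibrium state. It is ergodic, it has full support, and its drift is $P'(t)>0$. The pressure is $C^1$ on $(t_c,+\infty)$, and it is strictly convex there unless the family is rigid.
\item If $t_c$ is finite, then $P$ is constant on $(-\infty,t_c]$, and every equilibrium state for a parameter $t<t_c$ has zero drift.
\end{enumerate}
\end{theoremalph}

The substance is in item (1). Item (2) says that nothing else remains to be described, except at $t_c$ itself.

\begin{theoremalph}\label{thB}
If moreover $X$ is strongly hyperbolic, then $P$ is real-analytic on $(t_c,+\infty)$, and $P''>0$ there unless the family is rigid.
\end{theoremalph}

Now let the letters be independent, with law $(p_a)$ where all $p_a>0$, and take $\varphi=\log p_{a_1}$. By \cite{BMSS}, the sequence $\frac1nD(a_1\dots a_n)$ satisfies a large deviation principle with a convex rate function $I$, which vanishes only at the drift of the walk, and this drift is positive. Let $\alpha_c$ and $\alpha_{\max}$ be the limits of $P'(t)$ as $t$ decreases to $t_c$ and as $t\to+\infty$.

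\begin{theoremalph}\label{thC}
Assume that the family is not rigid. Then $t_c<0$, and $I$ is $C^1$ and strictly convex on $(\alpha_c,\alpha_{\max})$. It is real-analytic on this interval if $X$ is strongly hyperbolic. If $t_c$ is finite, then $I(\alpha)=t_c\alpha-P_0$ on $[0,\alpha_c]$. If $t_c=-\infty$, then $I=+\infty$ to the left of $\alpha_c$.
\end{theoremalph}

The groups $SL_2(\R)$ and $SL_2(\C)$ act on $\mathbb H^2$ and $\mathbb H^3$, with $d(o,Ao)=2\log\|A\|$. Strongly irreducible and proximal families are non-elementary. We therefore obtain:

\begin{corollaryalph}
Let $(A_a)_{a\in\CA}$ be a strongly irreducible and proximal family in $SL_2(\R)$ or $SL_2(\C)$. There is $t_*\in[-\infty,+\infty)$ such that
$$t\longmapsto\lim_{n\to\infty}\frac1n\log\sum_{|w|=n}e^{\varphi(w)}\|A_w\|^t$$
is constant on $(-\infty,t_*]$ and real-analytic on $(t_*,+\infty)$. Every $t>t_*$ has a unique equilibrium state, and its Lyapunov exponent is positive.
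\end{corollaryalph}

Both situations occur. Positive matrices give $t_*=-\infty$. The example of \cite{MQ} gives a finite $t_*$, and its corner shows that the affine piece in Theorem \ref{thC} can have positive length. We make no claim about equilibrium states at $t_c$, nor about groups of higher rank.

\subsection{Plan of the paper and main ingredients of the proof}
The method of \cite{Le} has three parts. One builds a Markov object without reference to any measure. One induces on it, with a free parameter $Z$ that penalizes the return time. One then shows that the critical value $Z_c$ of the induced series is smaller than the pressure, which turns the pressure into the solution of an implicit equation.

Section \ref{sec-geom} collects the geometric tools. The connectors used there are a form of the Schottky sets of \cite{AMS,BMSS,Go}, and the alignment lemma is as in \cite{Go}.

Section \ref{sec-markov} builds our substitute for the mille-feuilles of \cite{Le}. We fix a long word $s$ and cut a word at those occurrences of $s$ that separate its past from its future in $X$. A geometric threshold alone would not give the Markov property, so the definition of a cut is recursive.

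Section \ref{sec-induce} studies the induced system and proves that $Z_c<P(t)$ for all $t>t_c$. In \cite{Le} this step uses upper semi-continuity of the free energy, which we do not have for $t<0$. We argue in two steps instead. Long stretches of slow progress are exponentially rare, because $P(t)>P_0$. A word without such stretches can receive copies of $s$ at many places, so words with few cuts must be rare too. The second step is in the spirit of Kesten's pattern theorem \cite{Ke}, and the conclusion is an analogue of the mass gap of Ornstein--Zernike theory \cite{CC,IV}.

Section \ref{sec-end} finishes the proofs, and ends with analyticity.

\section{Words with good geometric properties}\label{sec-geom}

\subsection{Consequences of hyperbolicity}
Let $\Lambda=\max_{a\in\CA}D(a)$. The cancellation between two words is measured by
$$\Delta(u,v)=\tfrac12\bigl(D(u)+D(v)-D(uv)\bigr)=(g_u^{-1}o\cdot g_vo).$$
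It lies between $0$ and $\min\{D(u),D(v)\}$. It changes by at most $\Lambda$ when a letter is added at the beginning of $u$ or at the end of $v$. The definition gives
\begin{equation}\label{eq-cocycle}
\Delta(u,v)+\Delta(uv,w)=\Delta(u,vw)+\Delta(v,w).
\end{equation}
Prefixes and suffixes of a word include the empty word and the word itself. Every statement below has a mirror image, obtained by reading words backwards and inverting the isometries.

\begin{lemma}\label{lem-align}
If $\Delta(u,v)\le K$, $\Delta(v,w)\le K'$ and $D(v)>K+K'+\delta$, then $\Delta(u,vw)\le K+\delta$ and $\Delta(uv,w)\le K'+\delta$.
\end{lemma}
\begin{proof}
We have $(g_{vw}o\cdot g_vo)=D(v)-\Delta(v,w)>K+\delta$. By \eqref{eq-hyp},
$$K\ge\Delta(u,v)\ge\min\{\Delta(u,vw),(g_{vw}o\cdot g_vo)\}-\delta.$$
This gives the first bound, and the second is its mirror image.
\end{proof}

Fix $\eps>0$ with $e^{\eps\delta}\le\sqrt2$. The induction used to construct visual metrics \cite[III.H.3.21]{BH} shows that
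$$e^{-\eps(y_0\cdot y_n)_q}\le2\sum_{i<n} e^{-\eps(y_i\cdot y_{i+1})_q}$$
for any points $q,y_0,\dots,y_n$ with $n\ge1$. Hence there is $C_0$ such that, whenever $d(y_i,y_{i+1})\le\Lambda$ for all $i$,
\begin{equation}\label{eq-visual}
e^{-\eps(y_0\cdot y_n)_q}\le C_0\sum_{i=0}^ne^{-\eps d(q,y_i)}.
\end{equation}
Let $q_0,q_1,\dots$ be points spaced by $1$ along a geodesic. A ball of radius $r$ contains at most $2r+1$ of them. After increasing $C_0$ we thus have
\begin{equation}\label{eq-sum}
\sum_he^{-\eps d(q_h,x)/2}\le C_0\qquad\text{for every }x\in X.
\end{equation}

For $w=a_1\dots a_n$ we write $x_i=g_{a_1}\cdots g_{a_i}o$ for $0\le i\le n$. The next lemma says that a path that avoids the geodesic between its ends is slow.

\begin{lemma}\label{lem-slow}
Let $\ell\ge1$ be an integer. If $\Delta(w',w'')\ge A$ for every factorization $w=w'w''$ with $|w'|,|w''|\ge\ell$, then $D(w)\le C_0^2\bigl(2\ell+e^{-\eps A/2}|w|\bigr)$.
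\end{lemma}
\begin{proof}
Let $\gamma$ be a geodesic from $x_0$ to $x_n$. For $\ell\le i\le n-\ell$ we have $d(x_i,\gamma)\ge(x_0\cdot x_n)_{x_i}\ge A$. Let $q_h$, $0\le h\le D(w)$, be the integer points of $\gamma$. Since $(x_0\cdot x_n)_{q_h}=0$, inequality \eqref{eq-visual} gives
$$1\le C_0\sum_ie^{-\eps d(x_i,\gamma)/2}\,e^{-\eps d(q_h,x_i)/2}.$$
Sum over $h$ and use \eqref{eq-sum}.
\end{proof}

\subsection{Connectors and markers}
Take large powers of two independent loxodromic elements. This gives two different words $\mathsf u,\mathsf v$ of equal length and a constant $C$ such that:
\begin{itemize}
\item $\Delta(a,b)\le C$ for all $a,b\in\{\mathsf u,\mathsf v\}$;
\item $(g_{\mathsf u}o\cdot g_{\mathsf v}o)\le C$ and $(g_{\mathsf u}^{-1}o\cdot g_{\mathsf v}^{-1}o)\le C$;
\item $D(\mathsf u),D(\mathsf v)\ge2C+4\delta+1$.
\end{itemize}
The elements of $\CC=\{\mathsf{uu},\mathsf{uv},\mathsf{vu},\mathsf{vv}\}$ are the \emph{connectors}. We denote their length by $\ell_0$. A subword of a concatenation of copies of $\mathsf u$ and $\mathsf v$ is called \emph{straight}. A \emph{marker} is a non-empty straight word that is unbordered, meaning that no proper non-empty prefix is also a suffix. Two different occurrences of a marker in a word never overlap.

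\begin{lemma}\label{lem-conn}
There are positive constants $K_0,K_*,\beta_*$ with the following properties.
\begin{enumerate}
\item For all words $x,y$ there is $c\in\CC$ with $\Delta(x,cy)\le K_0$ and $\Delta(xc,y)\le K_0$.
\item If $y=y'y''$ is straight, then $\Delta(y',y'')\le K_*$ and $D(y)\ge\beta_*|y|-K_*$.
\item There are markers $s$ with $D(s)$ arbitrarily large.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By \eqref{eq-hyp} there are $a,b\in\{\mathsf u,\mathsf v\}$ with $\Delta(x,a)\le C+\delta$ and $\Delta(b,y)\le C+\delta$. Two applications of Lemma \ref{lem-align} give $\Delta(x,aby)\le C+2\delta$. In the same way $\Delta(xab,y)\le C+2\delta$.

(2) Let $x,y$ be concatenations of $\mathsf u$ and $\mathsf v$, and let $a\in\{\mathsf u,\mathsf v\}$. Induction with Lemma \ref{lem-align} gives $\Delta(a,y)\le C+\delta$ and $\Delta(x,a)\le C+\delta$. It follows that $\Delta(x,y)\le C+2\delta$ and $D(ay)\ge D(y)+1$. Passing to subwords costs a bounded amount.

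(3) For $N\ge3$ the word $\mathsf u^N\mathsf v$ is not a proper power. Otherwise the theorem of Fine and Wilf would give $\mathsf u=\mathsf v$. Its least cyclic permutation in lexicographic order is a Lyndon word, hence unbordered (see \cite{Lo} for both facts). This permutation is a subword of $(\mathsf u^N\mathsf v)^2$, so it is straight.
\end{proof}

\subsection{Regular times}
\begin{definition}
Fix $\beta>0$ and $L\ge0$, and consider the inequality
\begin{equation}\label{eq-reg}
D(y)\ge\beta|y|-L.
\end{equation}
A word is \emph{prefix-regular} if all its prefixes $y$ satisfy \eqref{eq-reg}, and \emph{suffix-regular} if all its suffixes do. A time $j\in\{0,\dots,n\}$ is \emph{regular} for $a_1\dots a_n$ if \eqref{eq-reg} holds for $y=a_{i+1}\dots a_{i'}$ whenever $0\le i\le j\le i'\le n$.
\end{definition}

These properties persist when $\beta$ decreases and $L$ increases.

\begin{lemma}\label{lem-pass}
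There is $L'=L'(\beta,L)$ such that, if $j$ is regular for $w$, then $\Delta(u,v)\le L'$ for every suffix $u$ of $a_1\dots a_j$ and every prefix $v$ of $a_{j+1}\dots a_n$.
\end{lemma}
\begin{proof}
We must bound $M=(x_k\cdot x_{k'})_{x_j}$ for $k\le j\le k'$. Let $q_h$, $0\le h\le M$, be the point at distance $h$ from $x_j$ on a geodesic from $x_j$ to $x_k$. Then $(x_j\cdot x_k)_{q_h}=0$. Inequality \eqref{eq-hyp} gives $(q_h\cdot x_{k'})_{x_j}\ge h-\delta$, that is, $(x_j\cdot x_{k'})_{q_h}\le\delta$. Apply \eqref{eq-visual} at $q_h$ to the two halves of the path and multiply:
\begin{align*}
e^{-\eps\delta}&\le C_0^2\sum_{i\le j\le i'}e^{-\eps(d(q_h,x_i)+d(q_h,x_{i'}))}\\
&\le C_0^2\sum_{i\le j\le i'}e^{-\eps d(x_i,x_{i'})/2}\,e^{-\eps d(q_h,x_i)/2}.
\end{align*}
Summing over $h$, and using \eqref{eq-sum} and the regularity of $j$, we get
$$Me^{-\eps\delta}\le C_0^3\sum_{m\ge0}(m+1)e^{-\eps(\beta m-L)/2}.\qedhere$$
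\end{proof}

\section{Construction of the Markov structure}\label{sec-markov}

In this section we fix a number $K\ge0$ and a marker $s$ such that
\begin{equation}\label{eq-marker}
D(s)\ge4K+6\delta+1.
\end{equation}

\subsection{Step 1. Pasts, futures and links}

\begin{definition}\label{def-link}
We define a set $\CF$ of \emph{futures} and a set $\CP$ of \emph{pasts} by induction on the length. A word $b$ is a \emph{link} if $bs\in\CF$ and $sb\in\CP$.
\begin{itemize}
\item A word is in $\CF$ if each of its prefixes $v$ either satisfies $\Delta(s,v)\le K$, or has the form $bsv'$ with $b$ a link and $v'$ a non-empty word of $\CF$.
\item A word is in $\CP$ if each of its suffixes $u$ either satisfies $\Delta(u,s)\le K$, or has the form $u'sb$ with $b$ a link and $u'$ a non-empty word of $\CP$.
\end{itemize}
\end{definition}

Since $v'$ and $u'$ are non-empty, the second alternative only involves shorter words. In effect, the geometric test is waived beyond a link. The next lemma shows that little is lost by this.

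\begin{lemma}\label{lem-link}
\begin{enumerate}
\item Prefixes of futures are futures, and suffixes of pasts are pasts. In particular, links belong to $\CF\cap\CP$.
\item If $b$ is a link, $v\in\CF$ and $u\in\CP$, then $bsv\in\CF$ and $usb\in\CP$.
\item If $v\in\CF$ and $u\in\CP$, then $\Delta(s,v)\le K+\delta$ and $\Delta(u,s)\le K+\delta$.
\item If $v\in\CF$ and $u\in\CP$, then $\Delta(us,v)\le K+2\delta$ and
$$D(u)+D(v)+1\le D(usv)\le D(u)+D(v)+D(s).$$
\end{enumerate}
\end{lemma}
\begin{proof}
Items (1) and (2) follow at once from the definition.

We prove (3) by induction on the length, for futures and pasts together. Let $v\in\CF$ with $\Delta(s,v)>K$. Write $v=bsv'$ as in Definition \ref{def-link}, with $b$ as short as possible.

We claim that $\Delta(s,bs)\le K$. If not, then $bs=b_1sv_1$ with $b_1$ a link and $v_1\in\CF$ non-empty. Occurrences of $s$ do not overlap, so $v_1=b_2s$. As $sb_2$ is a suffix of $sb$, the word $b_2$ is a link. By (2) we have $b_2sv'\in\CF$. Then $v=b_1s(b_2sv')$ contradicts the choice of $b$.

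By the induction hypothesis, $\Delta(b,s)$ and $\Delta(s,v')$ are at most $K+\delta$. Lemma \ref{lem-align} gives $\Delta(bs,v')\le K+2\delta$. Moreover $D(bs)\ge D(s)-2(K+\delta)>2K+3\delta$. A second application of Lemma \ref{lem-align}, with middle word $bs$, gives $\Delta(s,v)\le K+\delta$. The case of pasts is the mirror image.

Item (4) follows from (3), Lemma \ref{lem-align} and \eqref{eq-marker}.
\end{proof}

\subsection{Step 2. Cuts have the Markov property}

\begin{definition}
An occurrence $w=usv$ of the marker is a \emph{cut} of $w$ if $u\in\CP$ and $v\in\CF$. It is \emph{$K'$-tight} if $\Delta(u',s)\le K'$ and $\Delta(s,v')\le K'$ for every suffix $u'$ of $u$ and every prefix $v'$ of $v$. A link is \emph{prime} if it is not of the form $b'sb''$ with $b'$ and $b''$ links.
\end{definition}

By Definition \ref{def-link} and Lemma \ref{lem-link},
\begin{equation}\label{eq-tight}
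K\text{-tight}\ \Longrightarrow\ \text{cut}\ \Longrightarrow\ (K+\delta)\text{-tight}.
\end{equation}

\begin{proposition}\label{prop-markov}
\begin{enumerate}
\item Suppose that the cuts of $w$ are exactly the displayed occurrences in $w=u\,s\,b_1s\dots b_ks\,v$, where $k\ge0$. Then the $b_i$ are prime links, and each of $us$ and $sv$ has exactly one cut.
\item If $b_1,\dots,b_k$ are prime links, then the cuts of $s\,b_1s\dots b_ks$ are exactly the displayed occurrences.
\end{enumerate}
\end{proposition}
\begin{proof}
Consider two occurrences of $s$ in a word $u\,s\,b\,s\,v$. Items (1) and (2) of Lemma \ref{lem-link} show that
\begin{equation}\label{eq-two}
\text{both are cuts}\iff u\in\CP,\ \ b\text{ is a link},\ \ v\in\CF.
\end{equation}

In (1), the $b_i$ are links by \eqref{eq-two}. If some $b_i$ were not prime, Lemma \ref{lem-link}(2) would give one more cut of $w$. If $us$ had a second cut, then \eqref{eq-two} would give $u=u'sb$ with $u'\in\CP$ and $b$ a link, and this occurrence would also be a cut of $w$. The same applies to $sv$.

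In (2), the displayed occurrences are cuts by Lemma \ref{lem-link}(2). Any other occurrence lies inside some $b_i$. If it were a cut, then by \eqref{eq-two} it would split $b_i$ into two links.
\end{proof}

\subsection{Step 3. Abundance of links}

\begin{lemma}\label{lem-pad}
Given $\beta$ and $L$, there are a number $K_1$ and an integer $R$, independent of the marker $s$, with the following properties.
\begin{enumerate}
\item If $w$ is prefix-regular, there is $c\in\CC$ such that $\Delta(s,v)\le K_1$ for every prefix $v$ of $cw$. If $w$ is suffix-regular, there is $c'\in\CC$ such that $\Delta(u,s)\le K_1$ for every suffix $u$ of $wc'$.
\item If $w$ has both properties and $|w|\ge R$, there are $c,c'\in\CC$ such that $b=cwc'$ satisfies $\Delta(s,v)\le K_1$ for every prefix $v$ of $bs$, and $\Delta(u,s)\le K_1$ for every suffix $u$ of $sb$. In particular, $b$ is a link when $K\ge K_1$.
\end{enumerate}
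\end{lemma}
\begin{proof}
Let $w$ be prefix-regular, and choose $c$ with $\Delta(s,cw)\le K_0$. Let $w'$ be a prefix of $w$ of length $r$. By \eqref{eq-visual} with $q=o$, we have $(g_{w'}o\cdot g_wo)\ge\beta r-L''$, where $L''$ depends only on $\beta$ and $L$. Hence
$$(g_{cw'}o\cdot g_{cw}o)\ge\beta r-L''-\Lambda\ell_0.$$
This exceeds $K_0+\delta$ as soon as $r\ge r_0$, for some $r_0=r_0(\beta,L)$. In that case \eqref{eq-hyp} gives $\Delta(s,cw')\le K_0+\delta$. The remaining prefixes $v$ of $cw$ satisfy $\Delta(s,v)\le D(v)\le\Lambda(r_0+\ell_0)$. This argument and its mirror image prove (1) with some constant $K'$.

For (2), take these $c$ and $c'$, and set $K''=K'+\Lambda\ell_0$. Every prefix $v$ of $b$ has $\Delta(s,v)\le K''$, and every suffix $u$ of $b$ has $\Delta(u,s)\le K''$. Let $s=s's''$. By \eqref{eq-cocycle} and Lemma \ref{lem-conn}(2),
$$\Delta(b,s')\le\Delta(b,s)+\Delta(s',s'')\le K''+K_*.$$
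We have $D(b)\ge\beta R-L-2\Lambda\ell_0$, and we choose $R$ so that this exceeds $2K''+K_*+\delta$. Lemma \ref{lem-align} then gives $\Delta(s,bs')\le K''+\delta$. Suffixes of $sb$ are treated by the mirror argument. We take $K_1=K''+\delta$.
\end{proof}

\begin{lemma}\label{lem-embed}
Assume that $\beta\le\beta_*/3$, $L\ge K_*$ and $K\ge K_1(\beta,L)$. For every word $w$ there are links $b$ and $b^\circ$ such that $w$ is a subword of $b$ and
$$|b|-|b^\circ|=|w|+O(1),\qquad D(b)-D(b^\circ)=D(w)+O(1).$$
The error terms do not depend on $w$.
\end{lemma}
\begin{proof}
Let $y$ be a very long straight word. Choose connectors with $\Delta(y,cw)\le K_0$ and $\Delta(ycw,c'y)\le K_0$. Then $W=ycwc'y$ satisfies $D(W)=2D(y)+D(w)+O(1)$.

We check that $W$ is prefix-regular. Prefixes of $y$ satisfy \eqref{eq-reg}. A prefix that ends inside $cwc'$ has displacement at least $D(y)-\Lambda|w|-O(1)$. A longer prefix is obtained by removing from $W$ a suffix $y''$ of $y$, so its displacement is at least $D(W)-D(y'')\ge D(y)-O(1)$. All prefixes have length at most $2|y|+|w|+2\ell_0$. Hence \eqref{eq-reg} holds for all of them if $y$ is long enough. In the same way $W$ is suffix-regular.

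Lemma \ref{lem-pad} pads $W$ into a link $b$. To get $b^\circ$, repeat the construction with the same $y$ and with the empty word in place of $w$.
\end{proof}

\section{Inducing scheme over the prime links}\label{sec-induce}

\subsection{Induced potential and local equilibrium states}
We keep $K$ and $s$ as in \eqref{eq-marker}. In order to prove uniqueness later, we fix a second H\"older function $\psi$, and we write $P(\tau,t)$ for the pressure with $\varphi+\tau\psi$ in place of $\varphi$. This is a Lipschitz function of $(\tau,t)$. For $\theta=(\tau,t,Z)\in\R^3$ we set
$$F_\theta(w)=\varphi(w)+\tau\psi(w)+tD(w)-Z|w|.$$

Let $\CR$ be the set of words with at most two cuts, and let
$$Z_c(t)=\limsup_{n\to\infty}\frac1n\log\sum_{w\in\CR,\ |w|=n}e^{\varphi(w)+tD(w)}.$$
Let $\Omega$ be the interior of the set of $\theta$ for which $\sum_{w\in\CR}e^{F_\theta(w)}$ converges. It is convex. Since $\psi(w)$ and $D(w)$ are $O(|w|)$, it contains $(0,t,Z)$ for every $Z>Z_c(t)$.

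The alphabet of the induced system is the set of \emph{blocks}
$$\CB=\{bs:\ b\text{ is a prime link}\}.$$
We identify $\bb\in\CB^k$ with the concatenated word. By Proposition \ref{prop-markov}(2), different sequences of blocks give different words. For $k\ge1$, the word $\bb$ is a future and has the form $us$ with $u$ a past. Lemma \ref{lem-link}(4) therefore gives
\begin{equation}\label{eq-add}
\Delta(\bb,\bb')\le K+2\delta,\qquad F_\theta(\bb\bb')=F_\theta(\bb)+F_\theta(\bb')+O(1),
\end{equation}
locally uniformly in $\theta$. We set $Y_k(\theta)=\sum_{\bb\in\CB^k}e^{F_\theta(\bb)}$. On $\CB^\Z$, let $r$ be the length of the first block.

The Gibbs measures in the next proposition are those of the almost additive formalism, see \cite{IY}. We include the short argument.

\begin{proposition}\label{prop-local}
Assume that $\CB\ne\emptyset$. For $\theta\in\Omega$, the limit $Q(\theta)=\lim\frac1k\log Y_k(\theta)$ exists and is finite, and $Y_k(\theta)=e^{kQ(\theta)+O(1)}$. There is a unique invariant probability $m_\theta$ on $\CB^\Z$ such that
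\begin{equation}\label{eq-gibbs}
m_\theta[\bb]=e^{F_\theta(\bb)-kQ(\theta)+O(1)}\qquad\text{for all }k\text{ and all }\bb\in\CB^k.
\end{equation}
It is ergodic. The function $Q$ is $C^1$ on $\Omega$, and $\partial_ZQ=-\int r\,dm_\theta\le-1$.
\end{proposition}
\begin{proof}
For $b$ a prime link, $sbs$ belongs to $\CR$. Hence $Y_1$ is finite on $\Omega$. As $\Omega$ is open, the weights $e^{F_\theta}$ on $\CB$ have exponential tails in the length, locally uniformly in $\theta$. By \eqref{eq-add}, the sequence $\log Y_k$ is additive up to a bounded error. This gives the claims on $Y_k$, and $Q$ is convex, hence continuous.

Consider the probability on $\CB^N$ that is proportional to $e^{F_\theta}$. By \eqref{eq-add}, the probability of reading $\bb$ at any given position has the form \eqref{eq-gibbs}. Average over the positions and let $N\to\infty$ along a subsequence. By dominated convergence no mass is lost, and we obtain $m_\theta$.

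By \eqref{eq-add} and \eqref{eq-gibbs}, there is $c>0$ such that $m_\theta(E\cap E')\ge c\,m_\theta(E)m_\theta(E')$ for cylinders $E,E'$ defined on disjoint intervals of coordinates. So $m_\theta$ is ergodic. Two measures satisfying \eqref{eq-gibbs} are equivalent, hence equal. The constants are locally uniform, so uniqueness implies that $m_\theta$ depends continuously on $\theta$.

Let $\Phi_k=(\psi(\bb),D(\bb),-|\bb|)$, where $\bb$ consists of the first $k$ blocks, and let $G(\theta)=\lim\frac1k\int\Phi_k\,dm_\theta$. The convergence takes place at a uniform rate $O(1/k)$, by almost additivity. Each integral is continuous in $\theta$, because of the exponential tails. Thus $G$ is continuous. Next, \eqref{eq-gibbs} gives
$$Y_k(\theta')=e^{kQ(\theta)+O(1)}\int e^{\langle\theta'-\theta,\Phi_k\rangle}\,dm_\theta.$$
By Jensen's inequality, $G(\theta)$ is a subgradient of $Q$ at $\theta$. A convex function that has a continuous selection of subgradients is $C^1$, and so $\nabla Q=G$.
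\end{proof}

\subsection{From local to global equilibrium states}

\begin{proposition}\label{prop-global}
Assume that $\theta=(\tau,t,P(\tau,t))$ belongs to $\Omega$. Then $\CB\ne\emptyset$ and $Q(\theta)=0$. If $\tau=0$, there is an ergodic equilibrium state for $t$ that gives positive measure to every link.
\end{proposition}
\begin{proof}
Let $\theta'=(\tau,t,Z)\in\Omega$. The series $\sum_we^{F_{\theta'}(w)}$, taken over all words, converges for $Z>P(\tau,t)$ and diverges for $Z<P(\tau,t)$. It is at least $\sum_kY_k(\theta')$. By Proposition \ref{prop-markov}(1) and Lemma \ref{lem-link}(4), it is at most
$$S+CS^2\Bigl(1+\sum_{k\ge1}Y_k(\theta')\Bigr),\qquad\text{where }S=\sum_{w\in\CR}e^{F_{\theta'}(w)}<\infty.$$
Hence $\sum_kY_k(\theta')$ converges for $Z>P(\tau,t)$ and diverges for $Z<P(\tau,t)$. It follows that $\CB\neq\emptyset$ and, by continuity of $Q$, that $Q(\theta)=0$.

Let $\tau=0$. Concatenation of blocks sends the tower over $\CB^\Z$ with height $r$ into $\CA^\Z$. This map is injective. Indeed, the markers that end the blocks are exactly the occurrences of $s$ for which every word immediately to the left is a past and every word immediately to the right is a future. This is proved as in Proposition \ref{prop-markov}(2).

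Since $\bar r=\int r\,dm_\theta$ is finite, $m_\theta$ spreads over the tower into an ergodic invariant probability $\nu$ on $\CA^\Z$, which we also view as a measure on $\CA^\N$. Abramov's formula and the theorems of Birkhoff and Kingman give
$$\bar r\Bigl(h(\nu)+\int\varphi\,d\nu+t\chi(\nu)-P(t)\Bigr)=h(m_\theta)+\lim_{k\to\infty}\frac1k\sum_{\bb\in\CB^k}m_\theta[\bb]F_\theta(\bb).$$
By \eqref{eq-gibbs}, the right-hand side equals $Q(\theta)=0$. Finally, if $b$ is a link then $bs$ is a concatenation of blocks, so it has positive measure.
\end{proof}

\subsection{Upper bound for $Z_c$}
It remains to choose $K$ and $s$ so that Proposition \ref{prop-global} applies. We fix $t>t_c$, so that $P=P(t)>P_0$. The \emph{weight} of a word is $e^{\varphi(w)+tD(w)}$, and the weight of a set of words is the sum of their weights. A set of words is \emph{rare} if, for some $\eta>0$ and all large $n$, its words of length $n$ have weight at most $e^{n(P-\eta)}$.

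\begin{proposition}\label{prop-regular}
There are $\beta>0$ and $L$ such that the set of words $w$ with fewer than $|w|/2$ regular times is rare.
\end{proposition}
\begin{proof}
$\bullet$ \emph{Slow words.} Choose $P_1$ with $P_0<P_1<P$, and set $\gamma=P-P_1$. Choose $t'<t$ with $P(t')<P_1$, and then $\alpha>0$ with $P(t')+\alpha(t-t')<P_1$. Call a word $w$ \emph{slow} if $D(w)\le\alpha|w|$. Such a word satisfies $e^{tD(w)}\le e^{(t-t')\alpha|w|}e^{t'D(w)}$. So for large $m$, the slow words of length $m$ have weight at most $e^{mP_1}$.

$\bullet$ \emph{A factorization.} Choose $A>0$ with $C_0^2e^{-\eps A/2}\le\alpha/2$. Let $\ell\ge4A/\alpha$ be a large integer, to be fixed below, and let $\ell_1=4C_0^2\ell/\alpha$. Let $|w|=n\ge\ell$. Among the factorizations $w=w_1\dots w_k$ into pieces of length at least $\ell$, select one that minimizes
$$\sum_{i=1}^k\bigl(D(w_i)-2A\bigr).$$

Splitting a piece cannot lower this sum. Hence every piece satisfies the assumption of Lemma \ref{lem-slow}, and
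\begin{equation}\label{eq-long}
\text{every piece of length at least }\ell_1\text{ is slow.}
\end{equation}
Merging consecutive pieces cannot lower the sum either. Hence, for $i\le j$,
\begin{equation}\label{eq-merge}
D(w_i\dots w_j)\ge\sum_{l=i}^jD(w_l)-2A(j-i).
\end{equation}

$\bullet$ \emph{Slow pieces occupy little time.} Set $\rho=\alpha/(4(\alpha+\Lambda))$ and $\eta=\rho\gamma/48$. By \eqref{eq-merge} and the triangle inequality, the weight of $w$ is at most $e^{Ck}$ times the product of the weights of its pieces. Here $C$ depends only on $A$, $t$ and $\varphi$, and $k\le n/\ell$. We fix $\ell$ so large that:
\begin{itemize}
\item[--] $C/\ell\le\eta$;
\item[--] for $m\ge\ell$ we have $\Xi_m(t)\le e^{m(P+\eta)}$, and the slow words of length $m$ have weight at most $e^{mP_1}$;
\item[--] for large $n$, there are at most $e^{\eta n}$ ways to divide $[0,n]$ into integer intervals of length at least $\ell$ and to mark some of them.
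\end{itemize}
Then the words of length $n$ whose slow pieces have total length at least $\rho n/8$ have weight at most
$$e^{n(P+3\eta-\rho\gamma/8)}=e^{n(P-3\eta)}.$$
These words form a rare set.

$\bullet$ \emph{The other words have many regular times.} Let $\beta=\alpha/4$ and $L=2\Lambda\ell_1$. For an interval $J\subset[0,n]$ with integer endpoints, write $D(J)$ for the displacement of the corresponding subword.

If $j$ is not regular, there is an interval $J\ni j$ of positive length with $D(J)<\beta|J|-L$. Let $\widehat J$ be the smallest union of consecutive pieces that contains $J$, and let $S$ be the total length of the slow pieces in $\widehat J$. By \eqref{eq-long}, $|\widehat J|-|J|\le S+2\ell_1$. By \eqref{eq-merge},
$$D(\widehat J)\ge\alpha(|\widehat J|-S)-\frac{2A}{\ell}|\widehat J|\ge\frac\alpha2|\widehat J|-\alpha S.$$
Consequently
$$\frac\alpha4|\widehat J|-L>D(J)\ge\frac\alpha2|\widehat J|-(\alpha+\Lambda)S-L,$$
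which means that $S>\rho|\widehat J|$.

The intervals $\widehat J$ cover the times that are not regular. Extract a subfamily that covers the same set and in which no point lies in more than two intervals. Each $\widehat J$ contains at most $2|\widehat J|$ integers. So the number of times that are not regular is at most $4/\rho$ times the total length of the slow pieces of $w$. Outside the rare set found above, this is less than $n/2$.
\end{proof}

We decrease $\beta$ and increase $L$, if necessary, so that $\beta\le\beta_*/3$ and $L\ge K_*$. Let $L'$, $K_1$ and $R$ be given by Lemmas \ref{lem-pass} and \ref{lem-pad}. We increase $R$ so that
\begin{equation}\label{eq-R}
\beta R-L>K_1+L'+2\delta.
\end{equation}

\begin{theorem}\label{th-gap}
Let $K=K_1+2\delta$, and let $s$ be any marker satisfying \eqref{eq-marker}. Then $Z_c(t)<P(t)$.
\end{theorem}
\begin{proof}
Let $\CR_n$ be the set of words of length $n$ that have at most two cuts and at least $n/2$ regular times. By Proposition \ref{prop-regular}, it is enough to show that $\bigcup_n\CR_n$ is rare. Below, $C$ denotes constants that may depend on $s$, but not on $n$ or $k$.

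$\bullet$ \emph{Inserting markers.} Let $n$ be large. For each $w\in\CR_n$, fix a set of at least $n/(3R)$ regular times that are at distance at least $R$ from one another and from $0$ and $n$. Let $T$ be a subset of cardinality $k\ge1$. It divides $w$ into $w_0w_1\dots w_k$, with $|w_i|\ge R$. The word $w_i$ is prefix-regular for $i>0$, and suffix-regular for $i<k$.

Using Lemma \ref{lem-pad}, we add connectors to get
$$b_0=w_0c_0',\qquad b_i=c_iw_ic_i'\quad(0<i<k),\qquad b_k=c_kw_k,$$
and we set
$$w^T=b_0\,s\,b_1\,s\dots s\,b_k.$$
The marker also satisfies \eqref{eq-marker} with $K_1$ in place of $K$. For the constant $K_1$, the word $b_0$ is a past, $b_k$ is a future, and the other $b_i$ are links. So the $k$ inserted markers are cuts of $w^T$ for the constant $K_1$. By \eqref{eq-tight}, they are $(K_1+\delta)$-tight.

$\bullet$ \emph{The weight changes little.} Lemma \ref{lem-pass} gives $D(w)=\sum_iD(w_i)+O(k)$. Lemma \ref{lem-link}(4) gives $D(w^T)=\sum_iD(w_i)+O(k)$. Also $\varphi(w^T)=\varphi(w)+O(k)$. So the weight of $w$ is at most $C^k$ times that of $w^T$. The length of $w^T$ is $n'=n+k(|s|+2\ell_0)$.

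$\bullet$ \emph{Few tight occurrences are created.} Consider a $(K_1+\delta)$-tight occurrence of $s$ in $w^T$. Apart from at most $Ck$ exceptions, located near the insertions, it lies inside some $w_i=usv$, with $|u|\ge R$ if $i>0$ and $|v|\ge R$ if $i<k$. We claim that it is then $K$-tight as an occurrence in $w$.

A prefix $v'$ of $v$ satisfies $\Delta(s,v')\le K_1+\delta$, by tightness in $w^T$. The other words that follow this occurrence in $w$ have the form $vy$, where $i<k$ and $y$ is a prefix of $w_{i+1}\dots w_k$. The word $v$ ends at a regular time of $w$. Hence $D(v)\ge\beta R-L$, and $\Delta(v,y)\le L'$ by Lemma \ref{lem-pass}. Inequality \eqref{eq-R} and Lemma \ref{lem-align} give
$$\Delta(s,vy)\le K_1+2\delta=K.$$
The mirror argument deals with the words that precede the occurrence. This proves the claim.

By \eqref{eq-tight}, such an occurrence is a cut of $w$, and $w$ has at most two cuts. Therefore $w^T$ has at most $Ck+2$ occurrences of $s$ that are $(K_1+\delta)$-tight.

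$\bullet$ \emph{Counting.} All connectors have length $\ell_0$. So $(w,T)$ can be recovered from $w^T$ once we know which of its tight occurrences were inserted. The map $(w,T)\mapsto w^T$ is thus at most $2^{Ck+2}$-to-one.

Take $k=\lfloor\kappa n\rfloor$, with $0<\kappa<1/(3R)$. For each $w$ there are at least $(3R\kappa)^{-k}$ choices of $T$. Since $\Xi_{m+1}(t)\le C\,\Xi_m(t)$, we obtain
$$(3R\kappa)^{-k}\cdot\mathrm{weight}(\CR_n)\le C^k\,\Xi_{n'}(t)\le C_1^k\,\Xi_n(t),$$
where $C_1$ does not depend on $\kappa$. Choose $\kappa$ so small that $3R\kappa C_1\le e^{-1}$. The weight of $\CR_n$ is then at most $e^{-k}\Xi_n(t)=e^{n(P-\kappa)+o(n)}$.
\end{proof}

\section{End of the proofs}\label{sec-end}

\subsection{Proof of Theorem \ref{thA}}
Fix $t_0>t_c$, and take $K$ and $s$ from Theorem \ref{th-gap}. They do not depend on $\psi$. The point $\theta_0=(0,t_0,P(t_0))$ belongs to $\Omega$. By Proposition \ref{prop-global}, for $(\tau,t)$ close to $(0,t_0)$,
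\begin{equation}\label{eq-implicit}
Q\bigl(\tau,t,P(\tau,t)\bigr)=0.
\end{equation}
As $Q$ is $C^1$ and $\partial_ZQ\le-1$, the implicit function theorem shows that $P(\tau,t)$ is $C^1$ near $(0,t_0)$.

Proposition \ref{prop-global} provides an ergodic equilibrium state for $t_0$. By Lemma \ref{lem-embed}, it has full support. Let $\nu$ be any equilibrium state for $t_0$. Inequality \eqref{eq-var} gives
\begin{equation}\label{eq-tangent}
P(\tau,t)\ge P(0,t_0)+\tau\int\psi\,d\nu+(t-t_0)\chi(\nu).
\end{equation}
Hence $\int\psi\,d\nu=\partial_\tau P(0,t_0)$ and $\chi(\nu)=P'(t_0)$. Since $\psi$ is an arbitrary H\"older function, $\nu$ is unique. Moreover $P'(t_0)>0$, because $P$ is convex and $P(t_0)>P_0$.

Before turning to strict convexity, we record the following consequence of Lemma \ref{lem-embed}:
\begin{equation}\label{eq-rigid}
\text{if }D(\bb)-\alpha|\bb|\text{ is bounded on }\textstyle\bigcup_k\CB^k,\text{ then the family is rigid.}
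\end{equation}
Indeed, $D(b)-\alpha|b|$ is then bounded on all links, and comparing $b$ with $b^\circ$ bounds $D(w)-\alpha|w|$.

Suppose that $P$ is affine, with slope $\alpha$, on a neighbourhood of $t_0$. Let $t_1\ne t_0$ be close to $t_0$, and let $\theta_1=(0,t_1,P(t_1))$. By \eqref{eq-implicit}, $Q$ vanishes on the segment $[\theta_0,\theta_1]$. By Proposition \ref{prop-local},
$$\sum_{\bb\in\CB^k}\sqrt{m_{\theta_0}[\bb]\,m_{\theta_1}[\bb]}=e^{O(1)}\,Y_k\Bigl(\frac{\theta_0+\theta_1}2\Bigr)=e^{O(1)}.$$
For two different ergodic measures this sum would tend to $0$, by the ergodic theorem and the Cauchy--Schwarz inequality. So $m_{\theta_0}=m_{\theta_1}$. By \eqref{eq-gibbs}, the difference
$$F_{\theta_1}(\bb)-F_{\theta_0}(\bb)=(t_1-t_0)\bigl(D(\bb)-\alpha|\bb|\bigr)$$
is bounded, and the family is rigid by \eqref{eq-rigid}. This proves (1).

If $t_c$ is finite, then $P=P_0$ on $(-\infty,t_c]$, by monotonicity and continuity. Let $\nu$ be an equilibrium state for some $t_0<t_c$. Inequality \eqref{eq-tangent} still holds, and it forces $\chi(\nu)=0$. This proves (2).

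\subsection{Proof of Theorem \ref{thC}}
The variables $\frac1nD(a_1\dots a_n)$ are bounded. By Varadhan's lemma, $P(t)=\sup_\alpha(t\alpha-I(\alpha))$. As $I$ is convex and lower semi-continuous, it is the Legendre transform of $P$. Since $I$ is positive near $0$, we have $P(t)<0=P(0)$ for $t<0$. Hence $t_c<0$.

By Theorem \ref{thA}, $P'$ is an increasing homeomorphism from $(t_c,+\infty)$ onto $(\alpha_c,\alpha_{\max})$. On the latter interval, $I'$ is its inverse. So $I$ is $C^1$ and strictly convex there. If $X$ is strongly hyperbolic, Theorem \ref{thB}, proved below, shows that this inverse is analytic.

If $t_c$ is finite and $0\le\alpha\le\alpha_c$, then $t\alpha-P(t)$ is maximal at $t=t_c$. If $t_c=-\infty$ and $\alpha<\alpha_c$, then it tends to $+\infty$ as $t\to-\infty$.

\subsection{Proof of Theorem \ref{thB}}
We use the following standard facts about the full shift on a finite or countable alphabet $\CB$; see \cite[Section 2.6 and Lemma 4.8.8]{MU} and \cite{Sa}. Let $f_\theta$ be a family of functions on $\CB^\N$ that is affine in $\theta$. Assume that their variations on cylinders of length $m\ge1$ decay exponentially in $m$, and that $\sum_{b\in\CB}\exp(\sup_{[b]}f_\theta)$ is finite for $\theta$ in an open set. Then the pressure of $f_\theta$ is real-analytic on that set. Its second derivative in a given direction is the asymptotic variance, for the Gibbs measure, of the derivative of $f_\theta$ in that direction. This variance vanishes only if that function is cohomologous to a constant through a bounded function.

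Fix $t_0>t_c$, and take $K$ and $s$ as before. For a sequence of blocks $(\bb_1,\bb_2,\dots)$, consider
$$D(\bb_1\dots\bb_k)-D(\bb_2\dots\bb_k)=D(\bb_1)-2(x\cdot y),$$
where $x=g_{\bb_1}^{-1}o$ and $y=g_{\bb_2\dots\bb_k}o$. By \eqref{eq-add}, $0\le(x\cdot y)\le K+2\delta$.

Take two finite sequences that both begin with $\bb_1,\dots,\bb_m$, where $m\ge2$. Let $y,y'$ be the associated points, and let $z=g_{\bb_2\dots\bb_m}o$. Lemma \ref{lem-link}(4) gives $d(o,z)\ge m-1$. By \eqref{eq-add}, both $(y\cdot z)$ and $(y'\cdot z)$ are at least $d(o,z)-K-2\delta$. Hence $(y\cdot y')\ge m-O(1)$. Strong hyperbolicity now gives
$$\bigl|e^{-(x\cdot y)}-e^{-(x\cdot y')}\bigr|\le e^{-(y\cdot y')}\le Ce^{-m}.$$
Since $(x\cdot y)$ and $(x\cdot y')$ are bounded, they differ by $O(e^{-m})$. Thus the limit
$$\sigma(\bb_1,\bb_2,\dots)=\lim_{k\to\infty}\bigl(D(\bb_1\dots\bb_k)-D(\bb_2\dots\bb_k)\bigr)$$
exists, and its variations decay exponentially. By telescoping and \eqref{eq-add}, its $k$-th Birkhoff sum is $D(\bb_1\dots\bb_k)+O(1)$.

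Let $\widehat\varphi$ and $\widehat\psi$ be the Birkhoff sums of $\varphi$ and $\psi$ along the first block of the concatenated sequence. Their variations also decay exponentially. Set
$$f_\theta=\widehat\varphi+\tau\widehat\psi+t\sigma-Zr.$$
The $k$-th Birkhoff sum of $f_\theta$ is $F_\theta(\bb_1\dots\bb_k)+O(1)$. So for $\theta\in\Omega$, its pressure is $Q(\theta)$ and its Gibbs measure is $m_\theta$. It follows that $Q$ is real-analytic on $\Omega$. By \eqref{eq-implicit} and the analytic implicit function theorem, $P(\tau,t)$ is real-analytic near $(0,t_0)$.

Let $\alpha=P'(t_0)$. Differentiating \eqref{eq-implicit} once in $t$ shows that $\sigma-\alpha r$ has mean zero for $m_{\theta_0}$. Differentiating twice shows that $P''(t_0)\int r\,dm_{\theta_0}$ is its asymptotic variance. If $P''(t_0)=0$, then $\sigma-\alpha r$ has bounded Birkhoff sums. In that case $D(\bb)-\alpha|\bb|$ is bounded, and the family is rigid by \eqref{eq-rigid}. The proof is complete.

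\begin{remark}
The proof gives analyticity in $(\tau,t)$ jointly. This extends the result to non-elementary families in $GL_2$, for which $\|A_w\|=|\det A_w|^{1/2}e^{D(w)/2}$. The growth rate of $\sum e^{\varphi(w)}\|A_w\|^t$ is analytic near every $t$ at which it exceeds the value $P_0$ of the potential $\varphi+\frac t2\log|\det A_{a_1}|$.
\end{remark}

\end{document}
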